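\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={5.8in, 9.5in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fH}{\mathcal{H}}
\newcommand{\fE}{\mathcal{E}}
\newcommand{\fA}{\mathcal{A}}
\newcommand{\fG}{\mathcal{G}}
\newcommand{\fL}{\mathcal{L}}
\newcommand{\fR}{\mathcal{R}}
\newcommand{\fS}{\mathcal{S}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title{Limit Laws for the Front of Rough Super Brownian Motion on $\RR^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

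\begin{document}
\maketitle

\begin{abstract}
We determine how the support of the planar rough super-Brownian motion spreads, down to the order of its random fluctuations. On survival, the radius of the support at time $t$ is of order $t\sqrt{\log t}$ and has Gumbel fluctuations of order $t/\sqrt{\log t}$. In a fixed direction the front lags behind this radius by about $\frac12\log\log t$ units of fluctuation. On the angular scale $(\log t)^{-1/2}$ it converges to a stationary non-Gaussian process, given by a last passage problem on Poisson points. Both laws follow from an approximation of the support by a first passage model on the high peaks of the Anderson Hamiltonian.
\end{abstract}

\section{Introduction}

This paper identifies the limit law of the front of the rough super-Brownian motion in the plane. Perkowski and Rosati \cite{PR} obtained this process as a scaling limit of branching random walks in a static random environment. Its mass is created at a rate given by a spatial white noise $\xi$, so its mean evolves under the renormalized Anderson Hamiltonian $\fH=\Delta+\xi$.

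The noise contains small islands on which $\fH$ has a large eigenvalue. The best one within distance $r$ has an eigenvalue of about $\chi\log r$, where $\chi$ is a Gagliardo--Nirenberg constant \cite{CvZ,HsL}. Jin and Perkowski \cite{JP} asked whether mass can reach infinity in finite time by moving from island to island, and proved that it cannot. Their compactness argument leaves open how large the support is and which islands shape it.

We answer both questions. Let $\fR_t$ be the radius of the support at time $t$, and let $\fR_t(\theta)$ be its extent in direction $\theta$. With $b_t=\frac{\sqrt\chi}{4}\,t/\sqrt{\log t}$, we prove that, conditionally on survival and in law,
\[
 \frac{\fR_t-m_t}{b_t}\longrightarrow \text{Gumbel},\qquad
 \frac{\fR_t\big(z/\sqrt{2\log t}\big)-\tilde m_t}{b_t}\longrightarrow\fA(z).
\]
The centerings are deterministic, both are asymptotic to $t\sqrt{\chi\log t}$, and they differ by about $\frac12 b_t\log\log t$. The stationary process $\fA$ is the value of a Poisson last passage problem in which each visited point sets the rate of reward until the next one. Theorem \ref{thm.main} is the precise statement.

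These scales have a simple origin. Once reached, an island with eigenvalue $\lambda$ emits a circular wave with speed close to $\sqrt\lambda$. Competing islands have eigenvalues that differ by order one, so their speeds differ by a relative amount $1/\log t$. A detour by an angle $\theta$ has relative cost $\theta^2$. Hence a fixed direction can only use islands within an angle $(\log t)^{-1/2}$, and it uses a whole chain of them. The farthest point is free to choose its direction, and its fluctuation comes from a single island.

For branching Brownian motion in a homogeneous medium, the corresponding results are due to Bramson \cite{Bra} and to Lalley and Sellke \cite{LS}. In bounded one-dimensional random media, fronts have Gaussian fluctuations \cite{Nol,CD}. Compact support and growth of superdiffusions with function-valued mass creation are studied in \cite{EP,CE}. The closest earlier work on unbounded random media is that of Ortgiese and Roberts \cite{OR1,OR2}, on lattice branching random walks in a Pareto potential. Our passage time is a version of their lilypad model, and we borrow their induction over the peaks. In their setting the shape is random at first order. Here the randomness is a second order effect, and we know of no earlier limit law for a front in a white noise environment. Penalized maxima like the one behind our Gumbel law are familiar from the parabolic Anderson model \cite{ST}, and Poisson last passage limits from heavy-tailed percolation \cite{HM}.

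The main difficulty is that the speed of each wave is needed with relative error $o(1/\log t)$, uniformly over a region that contains many other islands. Spectral bounds are not that accurate. We do not compute the speed. We show instead that the cost of crossing a mesoscopic ball concentrates, so that by rotation invariance one deterministic function governs both the upper and the lower bound. This idea comes from the theory of Lyapunov exponents in Poissonian potentials \cite{Szn}. Concavity then gives the derivative of that function. Ehrhard's inequality does the same for the tail of the principal eigenvalue, so we do not need the sharp asymptotics conjectured in \cite{HsL}. The price is that $m_t$ and $\tilde m_t$ are defined implicitly: we only evaluate their leading order and that of their difference.

\section{Preliminaries and Notation}

\subsection{Basic notation}
We write $B(x,r)$ for the open Euclidean ball and identify $\RR^2$ with $\mathbb C$ when using angles. Asymptotic notation refers to $t\to\infty$, and ``w.h.p.'' means with probability tending to one. Set
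\[
 \chi=\sup_{f\in H^1(\RR^2)\setminus\{0\}}\frac{\|f\|_4^4}{\|\nabla f\|_2^2\|f\|_2^2},\qquad \rho=\frac2\chi .
\]
The following scales are used throughout:
\begin{gather*}
 a=\chi\log t,\qquad R=t\sqrt a,\qquad \eps=(2\log t)^{-1/2},\qquad L=\log(1/\eps),\qquad b_t=\tfrac12R\eps^2,\\
 \ell=\big\lceil e^{(\log t)^{2/3}}\big\rceil,\qquad r_0=(\log t)^{-5},\qquad \vartheta=e^{-\ell^4}.
\end{gather*}
Thus $\ell=t^{o(1)}$, while $e^{C\sqrt{\log t}}$ and all powers of $\log t$ are $\ell^{o(1)}$. We put $f_x=\1_{B(x,r_0)}$.

\subsection{The Anderson Hamiltonian}
Let $\xi$ be white noise on $\RR^2$, with law $\bP$, and let $\xi_\alpha$ be its mollification at scale $\alpha$ by a radial, compactly supported kernel. Let $\mathsf G$ be radial, compactly supported, smooth off the origin, and equal to $-\frac1{2\pi}\log|x|$ near the origin. For an arbitrary constant $c_0$ set
\[
 W_\alpha=\mathsf G*\xi_\alpha,\qquad C_\alpha=\mathbf E|\nabla W_\alpha|^2+c_0,\qquad Z_\alpha=\Delta W_\alpha+|\nabla W_\alpha|^2+\xi_\alpha-C_\alpha .
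\]
By \cite{HL}, $(W_\alpha,Z_\alpha)$ converges in $C^{3/4}_{\rm loc}\times C^{-1/4}_{\rm loc}$, with all moments, to a stationary limit $(W,Z)$. For a bounded open set $D$, the Dirichlet operator $\fH_D$ is the norm resolvent limit of $\Delta+\xi_\alpha-C_\alpha$, and $-\fH_D$ has the quadratic form
\[
 \fE(e^Wv,e^Wv)=\int e^{2W}|\nabla v|^2-\langle Z,e^{2W}v^2\rangle,\qquad v\in H^1_0(D);
\]
see \cite{MvZ}. We write $\Lambda(D)$ for its largest eigenvalue, $p^D_s$ for its heat kernel, and $G^D_\lambda=(\lambda-\fH_D)^{-1}$. The eigenvalue increases with $D$. The law of the family $(\fH_D)$ is invariant under Euclidean motions, and disjoint squares give independent operators.

\begin{theorem}[Hsu--Labb\'e \cite{HsL}, Theorems 1 and 2]\label{thm.HsL}
Let $Q^n$ be the centered square of side $n$. Almost surely $\Lambda(Q^n)\sim\chi\log n$. For every $\eta\in(0,1)$ there are $c_1,c_2,x_0>0$ such that for $n\ge1$ and $x\ge x_0$,
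\[
 \exp\big(-c_2xn^2e^{-(1-\eta)\rho x}\big)\le\bP(\Lambda(Q^n)\le x)\le\exp\big(-c_1xn^2e^{-(1+\eta)\rho x}\big).
\]
\end{theorem}

For a Lipschitz function $\eta$ the form satisfies
\begin{equation}\label{eq.product}
 \fE(\eta g,\eta g)=\fE(g,\eta^2g)+\int g^2|\nabla\eta|^2 .
\end{equation}
We use three standard consequences. If $\sum_S\eta_S^2=1$, with $\eta_S\in C_c^\infty(S)$, then
\begin{equation}\label{eq.IMS}
 \Lambda(D)\le\max_S\Lambda(S\cap D)+\Big\|\sum_S|\nabla\eta_S|^2\Big\|_\infty .
\end{equation}
If $\lambda\ge\Lambda(D)+\theta^2+1$, we have the Combes--Thomas bound
\begin{equation}\label{eq.CT}
 \|\1_AG^D_\lambda\1_B\|_{L^2\to L^2}\le e^{-\theta\operatorname{dist}(A,B)} .
\end{equation}
Finally, if $V$ is bounded, $\phi>0$ is continuous and $(V-\fH)\phi\ge0$ in $D$, then every bounded $g$ in the form domain with compact support in $D$ satisfies
\begin{equation}\label{eq.gs}
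 \int\phi^2|\nabla(g/\phi)|^2\le\fE(g,g)+\int Vg^2 .
\end{equation}

\subsection{Local estimates}
The next lemma is the partial Girsanov transform of \cite{KPvZ}. Its proof is in Appendix \ref{app}.

\begin{lem}\label{lem.conj}
Let $\Omega_t$ be the event that $\|W\|_{C^{3/4}}\le C\sqrt{\log t}$ and $\|Z\|_{C^{-1/4}}\le C\log t$ on every unit ball in $B(0,7R)$. For large $C$ it has probability at least $1-t^{-2}$. On $\Omega_t$ there are continuous functions $Y,q$ on $\RR^2$ with
\[
 \|Y\|_{C^{3/4}}\le C'\sqrt{\log t},\qquad\|q\|_\infty\le C'(\log t)^8,
\]
such that $\fE(e^Yv,e^Yv)=\int e^{2Y}(|\nabla v|^2-qv^2)$ for $v\in H^1_0(B(0,6R))$.
\end{lem}

So on any ball $\fH$ is conjugate to a uniformly elliptic operator with a bounded potential. Solutions $u$ of equations involving $\fH$ are understood as weak solutions for $e^{-Y}u$, and the comparison principle applies to them. Let $X$ be the diffusion with generator $e^{-2Y}\nabla\cdot e^{2Y}\nabla$. Write $E_x$ for its expectation, $\tau_D$ for its exit times, and
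\[
 \se_s=\exp\Big(Y(X_0)-Y(X_s)+\int_0^sq(X_{s'})\,ds'\Big).
\]
The Feynman--Kac formula reads $e^{s\fH_D}f(x)=E_x[\se_sf(X_s);\,s<\tau_D]$. Moreover, if $u$ is continuous and $\partial_su+\fH u=g$ with $g$ bounded, then $\se_su(s,X_s)-\int_0^s\se_{s'}g(s',X_{s'})\,ds'$ is a martingale until $X$ leaves $B(0,5R)$.

\begin{lem}\label{lem.local}
On $\Omega_t$, the following bounds hold uniformly in $B(0,6R)$ and for $0\le\lambda\le2a$.
\begin{enumerate}
\item[(a)] $p^D_s\le\ell^{o(1)}/s$ for $s\le r_0^2$, and $\|e^{s\fH_D}\|_{L^\infty\to L^\infty}\le\ell^{o(1)}e^{s\|q\|_\infty}$ for all $s$. If $0\le f\le1$ and $\lambda>\Lambda(D)$, then
\[
 \|G^D_\lambda f\|_\infty\le\ell^{o(1)}\Big(1+\frac{\|f\|_2}{\lambda-\Lambda(D)}\Big).
\]
\item[(b)] Let $D$ contain the $1$-neighborhood of the segment $[x,y]$. Then $p^D_s(x,y)\ge\ell^{-o(1)}$ if $|x-y|\le10r_0$ and $r_0^2/2\le s\le r_0^2$. Also $p^D_s(x,y)\ge e^{-s(\log t)^{11}}$ if $s\ge\max(1,|x-y|)$.
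\item[(c)] A positive solution of $\fH u=\lambda u$ in $B(x,4r_0)$ varies by a factor at most $\ell^{o(1)}$ on $B(x,r_0)$. A positive solution in $B(x,5)$ varies by a factor at most $e^{(\log t)^6}$ on $B(x,4)$.
\item[(d)] If $u\ge0$ and $\partial_su\le\fH u$ in $(s-1,s]\times B(x,1)$, then $u(s,x)\le\ell^{o(1)}\sup_{s-1<s'\le s}\|u(s')\|_{L^2(B(x,1))}$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $e^{|Y|}\le\ell^{o(1)}$, so the first bound in (a) follows from Nash's inequality and the second from the Feynman--Kac formula. For the third, write $G_\lambda=\int_0^se^{s'(\fH-\lambda)}ds'+e^{s(\fH-\lambda)}G_\lambda$ with $s=r_0^2/2$.

On balls of radius $100r_0$ the function $Y$ oscillates by at most $1$, and $r_0^2(|q|+\lambda)\le1$. After rescaling, all ellipticity constants are therefore universal. Part (d) and the first claims in (b) and (c) are then Moser's local boundedness and Harnack inequalities; see \cite[Chapter 8]{GT} and \cite{Stu}. The second claims follow by chaining, with $\lceil s/r_0^2\rceil$ and $O(1/r_0)$ steps respectively.
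\end{proof}

We also need an interior estimate, which plays the role of \cite[Theorem 4.1]{JP}. The proof, given in Appendix \ref{app}, is the energy argument of Brezis \cite{Bre}.

\begin{lem}\label{lem.KO}
Let $\kappa>0$, let $V$ be bounded, and suppose that $\fH-V\le\Lambda$ as a form on $B(x,n)$, with $\Lambda\ge0$. If $u\ge0$ and $\partial_su\le(\fH-V)u-\frac\kappa2u^2$ in $(0,s]\times B(x,n)$, then
\[
 \|u(s)\|_{L^2(B(x,n/2))}\le C_\kappa\,n\,(\Lambda+n^{-2}+s^{-1}).
\]
\end{lem}

\section{Rough Super Brownian Motion}

Fix $\kappa>0$. For non-negative $\varphi\in C_c^\infty(\RR^2)$, let $U_s\varphi$ be the non-negative solution of
\begin{equation}\label{eq.KPP}
 \partial_su=\fH u-\frac\kappa2u^2,\qquad u(0)=\varphi,
\end{equation}
constructed in \cite{PR,JP}. It is the locally uniform limit of the solutions with potential $\xi_\alpha-C_\alpha$, so it is a weak solution in the above sense.

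\begin{definition}[\cite{PR}]
Given $\xi$, the rough super-Brownian motion is the continuous process $\mu$ of finite measures, with law $\PP^\xi$ and filtration $(\mathcal F_s)$, such that
\begin{equation}\label{eq.laplace}
 \EE^\xi\big[e^{-\langle\mu(s+s'),\varphi\rangle}\mid\mathcal F_s\big]=e^{-\langle\mu(s),U_{s'}\varphi\rangle}.
\end{equation}
\end{definition}

We take $\mu(0)$ deterministic, non-zero and compactly supported, and write $\PP$ for the joint law of $(\xi,\mu)$. For non-negative $\phi\in C_c^\infty([0,s_1]\times\RR^2)$ we have
\begin{equation}\label{eq.occ}
 \EE^\xi\big[e^{-\int_0^{s_1}\langle\mu(s),\phi(s)\rangle ds}\big]=e^{-\langle\mu(0),u(0)\rangle},\qquad -\partial_su=\fH u-\frac\kappa2u^2+\phi,\quad u(s_1)=0 .
\end{equation}
This is \cite[Lemma 3.3]{JP}, whose proof by It\^o's formula applies unchanged when $\phi$ depends on time.

We record one comparison. Let $\psi$ be the ground state of $\fH_D$, normalized by $\sup\psi=1$, and suppose $\Lambda(D)\ge1$. Then $c(s)\psi$ is a subsolution of \eqref{eq.KPP} whenever $\dot c=\Lambda(D)c-\frac\kappa2c^2$. With $c_*=1/(1+\kappa)$, every non-negative solution $u$ therefore satisfies
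\begin{equation}\label{eq.logistic}
 u(s)\ge c\psi,\ \ 0<c\le1\quad\Longrightarrow\quad u(s')\ge c_*\psi\ \text{ for all }s'\ge s+\frac{\log(1/c)}{\Lambda(D)} .
\end{equation}

Let $\fS=\{\mu(s)\ne0\text{ for all }s\}$ be the event of survival. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem.persist}
For almost every $\xi$ we have $\PP^\xi(\fS)>0$. For every non-negative, non-zero $\varphi\in C_c^\infty$, we have $\langle\mu(s),\varphi\rangle/s\to\infty$ in probability under $\PP^\xi(\,\cdot\mid\fS)$ as $s\to\infty$.
\end{lem}

The front is described by
\[
 \fR_t=\sup\{|x|:x\in\supp\mu(t)\},\qquad \fR_t(\theta)=\sup\{r\ge0:\mu(t)(B(re^{i\theta},1))>0\}.
\]

\begin{definition}\label{def.A}
Let $\Pi$ be a Poisson process of points $(s,z,h)\in(0,1)\times\RR\times\RR$ with intensity $ds\,dz\,e^{-h}dh$. For $M>0$ set
\[
 \fL_M(z)=\sup\sum_{j=0}^k\Big[h_j(s_{j+1}-s_j)-\frac{(z_{j+1}-z_j)^2}{s_{j+1}-s_j}\Big].
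\]
The supremum is over $k\ge0$ and points $(s_j,z_j,h_j)\in\Pi$, $1\le j\le k$, with $s_1<\dots<s_k$. The endpoints are $(s_0,z_0,h_0)=(0,0,-M)$ and $(s_{k+1},z_{k+1})=(1,z)$. The quantity $\fL_M(z)$ decreases in $M$, and we put
\[
 \fA(z)=z^2+\lim_{M\to\infty}\fL_M(z).
\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm.main}
Let $b_t=\frac{\sqrt\chi}4\,t/\sqrt{\log t}$. There are deterministic $m_t,\tilde m_t$, independent of $\kappa$ and $\mu(0)$, with
\[
 m_t\sim\tilde m_t\sim t\sqrt{\chi\log t},\qquad m_t-\tilde m_t\sim\tfrac12\,b_t\log\log t,
\]
such that the following holds under $\PP(\,\cdot\mid\fS)$.
\begin{enumerate}
\item[(i)] For every $u\in\RR$, the probability that $\fR_t\le m_t+ub_t$ converges to $\exp(-2\pi e^{-u})$.
\item[(ii)] In the sense of finite-dimensional distributions,
\[
 \Big(\frac{\fR_t\big(z/\sqrt{2\log t}\big)-\tilde m_t}{b_t}\Big)_{z\in\RR}\Longrightarrow(\fA(z))_{z\in\RR}.
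\]
The process $\fA$ is finite and stationary, and $\log P(\fA(0)>u)\sim-u$ as $u\to\infty$.
\end{enumerate}
Both statements remain true if $\supp\mu(t)$ is replaced by $\bigcup_{s\le t}\supp\mu(s)$.
\end{theorem}

The proof has three steps. Section \ref{sec.cross} determines the cost of crossing the medium at a given energy. Section \ref{sec.islands} uses it to show that the support is close to a sublevel set of a passage time $T$, which depends only on the environment. Section \ref{sec.proof} finds the limit law of $T$.

\section{Crossing estimates}\label{sec.cross}

Let $I=[0.95a,1.05a]$. This section proves the following estimate.

\begin{theorem}\label{thm.cross}
There is a deterministic, increasing, concave function $\gamma=\gamma_t$ on $I$, with $\gamma(\lambda)=(1+o(1))\sqrt\lambda$ uniformly, such that w.h.p.\ the following hold.
\begin{enumerate}
\item[(i)] For all $\lambda\in I$, all open $D\subset B(0,3R)$ with $\Lambda(D)\le\lambda-1/\ell$, and all $z\in D$,
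\[
 E_z\Big[\sup_{s\le\tau_D}\se_s\,e^{-\lambda s+\gamma(\lambda)|X_s-z|}\Big]\le\exp(R\ell^{-1/5}).
\]
\item[(ii)] Let $\lambda\in[0.99a,1.01a]$ and $x,y\in B(0,4R)$. If a non-negative solution of \eqref{eq.KPP} satisfies $u(s)\ge\vartheta^2f_y$, then there are $s'\ge s$ and $c\in(0,1]$ such that $u(s')\ge c$ on $B(x,\ell)$ and
\[
 \lambda(s'-s)+\log(1/c)\le\gamma(\lambda)|x-y|+R\ell^{-1/5}.
\]
\end{enumerate}
\end{theorem}

For $x\in B(0,5R)$ put $D_x=B(x,\ell^2)$. We call $x$ \emph{good} if $\Lambda(D_x)\le0.9a$, and \emph{bad} otherwise. We call $y$ \emph{admissible} for $x$ if $\big||x-y|-\ell\big|\le2$. Define
\[
 F_\lambda(x,y)=-\log\int_0^\infty e^{-\lambda s}\langle f_x,e^{s\fH_{D_x}}f_y\rangle\,ds .
\]
For $\lambda>\Lambda(D_x)$ this equals $-\log\langle f_x,Gf_y\rangle$, where $G=G_\lambda^{D_x}$, and it is increasing and concave in $\lambda$. By Theorem \ref{thm.HsL}, a point is bad with probability at most $t^{-1.8+o(1)}$. So by Markov's inequality, w.h.p.
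\begin{equation}\label{eq.bad}
 \#\{x\in\ZZ^2\cap B(0,5R):x\text{ is bad}\}\le R^{1/4}.
\end{equation}

\begin{lem}\label{lem.grad}
On $\Omega_t$, let $\Lambda(D_x)\le0.92a$, let $y$ be admissible and let $\lambda\in I$. Then $\nu=(Gf_x)(Gf_y)/\langle f_x,Gf_y\rangle$ satisfies
\[
 \partial_\lambda F_\lambda(x,y)=\int\nu\le\ell^{1+o(1)},\qquad\|\nu\|_2^2\le\ell^{1+o(1)}.
\]
\end{lem}
\begin{proof}
Lemma \ref{lem.local}(b), used at times $s\in[2\ell,2\ell+1]$, gives $F_\lambda\le\ell(\log t)^{12}$. Also $F_{\lambda-1}\ge0$, since the resolvent has norm at most one. By concavity, $\partial_\lambda F_\lambda\le F_\lambda-F_{\lambda-1}$, which proves the first claim.

Put $\phi=Gf_x$ and $\phi'=Gf_y$. Let $|z-x|\le\ell^2-1$ and $B=B(z,r_0)$. The function $\phi$ varies by a factor at most $\ell^{o(1)}$ on $B$. This follows from Lemma \ref{lem.local}(c) if $|z-x|\ge5r_0$. Otherwise parts (a) and (b) give $\ell^{-o(1)}\le\phi\le\ell^{o(1)}$ on $B$. The same holds for $\phi'$.

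The strong Markov property at the hitting time of $\overline B$ shows that, on all of $D_x$,
\[
 \phi'\ge\frac{\inf_B\phi'}{\|G\1_B\|_\infty}\,G\1_B .
\]
We have $\|G\1_B\|_\infty\le\ell^{o(1)}$ by Lemma \ref{lem.local}(a). Integrating against $f_x$ therefore gives
\[
 \langle f_x,\phi'\rangle\ge\ell^{-o(1)}\phi'(z)\int_B\phi\ge\ell^{-o(1)}\phi(z)\phi'(z).
\]
Thus $\nu\le\ell^{o(1)}$ on $B(x,\ell^2-1)$, and this ball contributes at most $\ell^{1+o(1)}$ to $\|\nu\|_2^2$. By \eqref{eq.CT} with $\theta=1$, the rest of $D_x$ contributes at most $\ell^{o(1)}e^{-2(\ell^2-2)+2F_\lambda}\le1$.
\end{proof}

\begin{lem}\label{lem.conc}
There are an event $\Omega_t'\subset\Omega_t$ with $\bP(\Omega'_t)\to1$ and deterministic intervals $J_\lambda$ of length $\ell^{2/3}$ with the following property. On $\Omega'_t$ we have $F_\lambda(x,y)\in J_\lambda$ for all $\lambda\in I$, all good $x\in\ZZ^2\cap B(0,5R)$ and all admissible $y$.
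\end{lem}
\begin{proof}
Fix $\lambda$ and $x,y$ with $|x-y|=\ell$, and let $A=\Omega_t\cap\{x\text{ is good}\}$. Denote by $F^\alpha,\nu^\alpha$ the objects built from $\xi_\alpha-C_\alpha$. Let $A^\alpha$ be the event that $(W_\alpha,Z_\alpha)$ obeys the bounds defining $\Omega_t$ with $C$ doubled, and that the mollified eigenvalue on $D_x$ is at most $0.92a$. Lemma \ref{lem.grad} holds on $A^\alpha$ with the same proof, uniformly in $\alpha$.

The function $\nu^\alpha$ is the mean occupation density of the normalized Feynman--Kac path measure. So for $\xi\in A^\alpha$ and $g\in L^2$, with mollification $g_\alpha$, Jensen's inequality gives
\[
 F^\alpha(\xi+g)\le F^\alpha(\xi)-\int\nu^\alpha g_\alpha\le F^\alpha(\xi)+\ell^{1/2+o(1)}\|g\|_2 .
\]
Two events at Cameron--Martin distance $d$ have probabilities whose product is at most $e^{-d^2/4}$ \cite{Mau}. Apply this to $A^\alpha\cap\{F^\alpha\le u\}$ and $\{F^\alpha\ge u+\frac12\ell^{3/5}\}$, and let $\alpha\to0$ with $t$ fixed. For every $u$ we obtain
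\[
 \bP(A,\,F\le u)\;\bP(A,\,F\ge u+\ell^{3/5})\le\exp(-\ell^{1/5-o(1)}).
\]
Since $\bP(A)\ge3/4$, the probability that $A$ occurs and $F$ is farther than $\ell^{3/5}$ from its median is at most $8\exp(-\ell^{1/5-o(1)})$. By Euclidean invariance, the median does not depend on $(x,y)$.

This probability decays faster than any power of $t$. We take a union bound over $x\in\ZZ^2\cap B(0,5R)$, over a $1$-net of the circle $|y-x|=\ell$, and over a grid of mesh $1/\ell$ in $I$. Lemma \ref{lem.local}(c), applied to $Gf_x$, extends the result to all admissible $y$. The bound on $\partial_\lambda F$ extends it to all $\lambda\in I$.
\end{proof}

\begin{lem}\label{lem.first}
In probability, $F_\lambda(0,(\ell,0))/(\ell\sqrt\lambda)\to1$ uniformly in $\lambda\in I$.
\end{lem}
\begin{proof}
Theorem \ref{thm.HsL} gives $\Lambda(D_0)/a\to0$, so the lower bound follows from \eqref{eq.CT}.

For the upper bound fix $\delta>0$ and let $W'=\mathsf G(\cdot/\delta)*\xi$. This Gaussian field has variance $c\delta^2$ and a finite range of dependence, and $W-W'$ is smooth. Let $\beta$ be a smooth probability density on $B(0,1)$, and define the Lipschitz function $\eta\ge0$ by $\eta^2=\int_0^\ell\beta(\cdot-(s,0))\,ds$. Put $\phi=G^{D_0}_\lambda f_0$, $v=e^{-W'}\phi$ and $g=e^{W'}\eta$. Then \eqref{eq.gs} reads
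\[
 \big\|e^{W'}(\eta\nabla\log v-\nabla\eta)\big\|_2^2\le\lambda\int e^{2W'}\eta^2+\fE(g,g).
\]
By stationarity and the moment bounds on $(W,Z)$, both $|\fE(g,g)|$ and $\|e^{W'}\nabla\eta\|_2^2$ have expectation at most $C_\delta\ell$. They are therefore $o(a\ell)$ in probability. By the law of large numbers, $\int e^{\pm2W'}\eta^2=\ell(e^{2c\delta^2}+o(1))$. The Cauchy--Schwarz inequality now gives
\begin{align*}
 \int\big(\beta-\beta(\cdot-(\ell,0))\big)\log v&=-\int\eta^2\,\partial_1\log v\\
 &\le\|e^{W'}\eta\nabla\log v\|_2\,\|e^{-W'}\eta\|_2\le(e^{2c\delta^2}+o(1))\,\ell\sqrt\lambda .
\end{align*}
By Lemma \ref{lem.local}(b) and (c), the left side is at least $F_\lambda(0,(\ell,0))-\ell^{o(1)}$ w.h.p. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cross}]
For each large $t$, choose one realization of the noise in $\Omega'_t$ in which $0$ is good and the ratio in Lemma \ref{lem.first} is uniformly $1+o(1)$. Define $\gamma(\lambda)=F_\lambda(0,(\ell,0))/\ell$ in that realization. This function has the stated properties. We now work on $\Omega'_t$ and assume \eqref{eq.bad}. For good lattice points $x$ and admissible $y$ we then have
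\begin{equation}\label{eq.Fgamma}
 |F_\lambda(x,y)-\ell\gamma(\lambda)|\le\ell^{2/3}.
\end{equation}

\textit{Proof of (i).} The process $A_s=\exp\int_0^s(q(X)-\lambda)$ satisfies $\sup_{s\le\tau_D}A_s\le1+\|q\|_\infty\int_0^{\tau_D}A_s\,ds$. So Lemma \ref{lem.local}(a) gives, for every $w$,
\begin{equation}\label{eq.crude}
 E_w\Big[\sup_{s\le\tau_D}\se_se^{-\lambda s}\Big]\le\ell^{o(1)}\big(1+\|G^D_\lambda1\|_\infty\big)\le R^2 .
\end{equation}

Let $x$ be a good lattice point, let $|w-x|\le1$, and let $\varsigma$ be the exit time from $B(x,\ell)$. Put $\Phi=\sum_yG^{D_x}_\lambda f_y$, the sum being over an $r_0$-net of the circle $\partial B(x,\ell)$ with $\ell^{1+o(1)}$ points. On this circle $\Phi\ge\ell^{-o(1)}$, by Lemma \ref{lem.local}(b). The strong Markov property, Lemma \ref{lem.local}(c) and \eqref{eq.Fgamma} yield
\begin{equation}\label{eq.exit}
 E_w[\se_\varsigma e^{-\lambda\varsigma}]\le\ell^{o(1)}\Phi(w)\le\exp\big(-\ell\gamma(\lambda)+2\ell^{2/3}\big).
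\end{equation}

Let $\varsigma_k$ be the exit time from $B(z,k(\ell+2))$. Starting from a point $w$ on the $k$-th circle, the path leaves $B(x,\ell)$ before $\varsigma_{k+1}$, where $x$ is the lattice point nearest to $w$. Suppose that no bad lattice point lies within distance $1$ of this circle. Then \eqref{eq.exit}, followed by \eqref{eq.crude}, gives
\[
 E_w\big[\se_{\varsigma_{k+1}}e^{-\lambda\varsigma_{k+1}};\ \varsigma_{k+1}\le\tau_D\big]\le\exp\big(-(\ell+2)\gamma(\lambda)+\ell^{3/4}\big).
\]
For the remaining circles, at most $R^{1/4}$ in number, we use the bound $R^2$. Multiply these bounds, apply \eqref{eq.crude} once more on $[\varsigma_k,\varsigma_{k+1}]$, and sum over $k\le6R/\ell$. The expectation in (i) is then at most
\[
 R\exp\big(6R\ell^{-1/4}+(R^{1/4}+1)\ell^2\big)\le\exp(R\ell^{-1/5}).
\]

\textit{Proof of (ii).} Small solutions are almost linear. Let $0\le f\le\vartheta$ and $s'\le\ell^2$. By Lemma \ref{lem.local}(a), $e^{s'\fH_D}f\le e^{\ell^3}\vartheta$, so $e^{-s'/\ell^3}e^{s'\fH_D}f$ is a subsolution of \eqref{eq.KPP}. Hence
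\begin{equation}\label{eq.linear}
 u(s)\ge f\quad\Longrightarrow\quad u(s+s')\ge\tfrac12e^{s'\fH_D}f .
\end{equation}
With Lemma \ref{lem.local}(b) we obtain, for $c\le\vartheta$ and $2\le s'\le\ell^2$,
\begin{equation}\label{eq.slow}
 u(s)\ge cf_y\quad\Longrightarrow\quad u(s+s')\ge c\,e^{-s'(\log t)^{12}}\ \text{ on }B(y,s'/2).
\end{equation}

Next let $x'$ be a good lattice point and $y'$ admissible for it. Put $k(s)=\langle f_{x'},e^{s\fH_{D_{x'}}}f_{y'}\rangle$, $s_1=\frac23\ell/\sqrt a$ and $\delta=a/100$. Since $\gamma(\lambda)-\gamma(\lambda-\delta)\le0.0051\sqrt a$ and $\delta s_1\ge0.0066\,\ell\sqrt a$, the estimate \eqref{eq.Fgamma} gives
\[
 \int_{s_1}^\infty e^{-\lambda s}k(s)\,ds\le e^{-\delta s_1-F_{\lambda-\delta}}\le\tfrac12e^{-F_\lambda}.
\]
So there is $s'\le s_1$ with $k(s')\ge e^{\lambda s'-F_\lambda}/(2s_1)$. Moreover $e^{(s'+1)\fH_{D_{x'}}}f_{y'}\ge e^{-(\log t)^{11}}k(s')f_{x'}$. By \eqref{eq.linear}, for $c\le\vartheta$,
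\begin{equation}\label{eq.fast}
 u(s)\ge cf_{y'}\quad\Longrightarrow\quad u(s+s'+1)\ge c\,e^{\lambda(s'+1)-\ell\gamma(\lambda)-\ell^{3/4}}f_{x'} .
\end{equation}
The exponential factor is less than one, because $\lambda s_1\le0.7\,\ell\gamma(\lambda)$. So the amplitude stays below $\vartheta$, and the step can be iterated.

Mark points at spacing $\ell$ on the segment from $y$ to $x$, and round them to $\ZZ^2$. Move to each good point by \eqref{eq.fast}, and to each bad point by \eqref{eq.slow} with $s'=3\ell$. Finish by \eqref{eq.slow} with $s'=6\ell$. Consider the quantity $\lambda\cdot(\text{elapsed time})+\log(1/\text{amplitude})$, which starts at $2\ell^4$. It grows by $\ell\gamma(\lambda)+\ell^{3/4}$ in a good step, and by at most $\ell^2$ in any other step. There are at most $|x-y|/\ell$ good steps and $R^{1/4}+1$ others, which proves (ii).
\end{proof}

\section{Propagation along islands}\label{sec.islands}

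Tile the plane by the open squares of side $\ell$ centered at the points of $\ell\ZZ^2$. Their principal eigenvalues are independent, with common tail $\bar F(x)=\bP(\Lambda(Q^\ell)>x)$.

\begin{lem}\label{lem.quantile}
For large $t$ and $|h|\le90L$ there is a unique $\lambda(h)$ with $\bar F(\lambda(h))=\ell^2R^{-2}e^{-h}$, and $\lambda(h)\sim a$. The function $\sigma(h)=\gamma(\lambda(h))/\lambda(h)$ is strictly decreasing. Uniformly in $|h|,|h'|\le90L$,
\begin{equation}\label{eq.sigma}
 \sigma(h)\sim a^{-1/2},\qquad\frac{\sigma(h')}{\sigma(h)}=1-(1+o(1))\frac{\eps^2}2(h'-h).
\end{equation}
\end{lem}
\begin{proof}
Let $\Phi$ be the standard normal distribution function. For mollified noise the principal eigenvalue is a convex function of $\xi$. By Ehrhard's inequality \cite{Ehr}, the composition of $\Phi^{-1}$ with its distribution function is concave. This passes to the limit, so $\beta=\Phi^{-1}(1-\bar F)$ is concave.

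Theorem \ref{thm.HsL} gives $\bar F(x)=e^{-(1+o(1))\rho x}$ uniformly on $[a/2,2a]$. Hence $\beta(x)\sim\sqrt{2\rho x}$ there, and $\bar F$ is continuous inside this interval. Locally uniform convergence of concave functions to a smooth limit implies convergence of their one-sided derivatives. So for $x\sim a$,
\[
 \beta'(x)\sim\sqrt{\rho/(2a)},\qquad-(\log\bar F)'(x)\sim\beta(x)\beta'(x)\to\rho,\qquad\gamma'(x)\sim1/(2\sqrt a).
\]
Since $\rho a=2\log t=\eps^{-2}$, we obtain $\lambda(h)\sim a$, $\lambda'(h)\to1/\rho$ and $(\log\sigma)'(h)\sim-1/(2\rho a)=-\eps^2/2$. Integration gives \eqref{eq.sigma}.
\end{proof}

Put $h_0=-90L$. An \emph{island} is a tile with center in $B(0,4R)$ and eigenvalue larger than $\lambda(h_0)$. A tile with eigenvalue $\lambda$ has \emph{height} $h=-\log(R^2\ell^{-2}\bar F(\lambda))$. Thus the heights are independent, and each exceeds $h\in[-90L,90L]$ with probability $\ell^2R^{-2}e^{-h}$.

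List the islands $Q_1,\dots,Q_N$ by increasing height, with centers $x_i$, heights $h_i$ and eigenvalues $\lambda_i$. Add the index $0$, with $x_0=0$ and $\lambda_0=\lambda(h_0)$. Put $\sigma_i=\sigma(h_i)$ and
\[
 V_j=B(0,3R)\setminus\bigcup_{k>j}\overline{Q_k}.
\]

\begin{lem}\label{lem.islands}
W.h.p.\ the following hold.
\begin{enumerate}
\item[(a)] $N\le(\log t)^{46}$ and $h_N\le\log L$. The closed islands are disjoint from each other and from $B(0,2\ell)$. Some island has its center in $B(0,R(\log t)^{-20})$.
\item[(b)] $\Lambda(V_j)\le\lambda_j+C/\ell$ for $0\le j\le N$, and $\Lambda(B(0,4R))\le2a$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from independence and first moments, since $e^{-h_0}=(2\log t)^{45}$. The last claim in (b) is Theorem \ref{thm.HsL}.

For the first claim, apply \eqref{eq.IMS} with a regular cover by squares $S$ of side $\sqrt\ell$, so that the error is $C/\ell$. If $S$ lies in one tile, then $S\cap V_j$ is empty or has eigenvalue at most $\lambda_j$. At most $CR^2\ell^{-3/2}$ other squares meet $B(0,3R)$. A tile contains $c\ell$ disjoint translates of $S$, so independence gives $\bP(\Lambda(S)>\lambda_0)\le C\bar F(\lambda_0)/\ell$. The expected number of those other squares with $\Lambda(S)>\lambda_0$ is therefore at most $C\ell^{-1/2}(\log t)^{45}$, which tends to zero.
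\end{proof}

A \emph{chain} to $x$ is a polygonal path that starts at $x_0$, passes through centers of islands and ends at $x$. A leg leaving $x_i$ takes time $\sigma_i$ per unit length. Define the passage time
\[
 T(x)=\min\Big\{\sum_{j=0}^{k-1}\sigma_{i_j}|x_{i_{j+1}}-x_{i_j}|+\sigma_{i_k}|x-x_{i_k}|\ :\ k\ge0,\ i_0=0\Big\}.
\]
By the triangle inequality, the minimum is attained by a chain with increasing indices. The function $T$ is $\sigma_0$-Lipschitz, and
\begin{equation}\label{eq.triangle}
 \sigma_N|x|\le T(x)\le T(x_j)+\sigma_j|x-x_j| .
\end{equation}
In particular $T(x)\ge(2-o(1))t$ for $|x|\ge2R$.

\begin{theorem}\label{thm.approx}
Let $\delta_t=R(\log t)^{-5}$. With probability tending to one under $\PP(\,\cdot\mid\fS)$,
\[
 \bigcup_{s\le t}\supp\mu(s)\subset\{T\le t+\delta_t\},\qquad \mu(t)(B(x,1))>0\ \text{ whenever }T(x)\le t-\delta_t .
\]
\end{theorem}

\begin{proof}
We fix an environment satisfying Theorem \ref{thm.cross} and Lemma \ref{lem.islands}.

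\textit{Step 1: reduction of the first claim to a linear estimate.} Put $\Theta=R\ell^{-1/6}$, so that $(N+2)\Theta\le\delta_t$. Consider the relatively open set
\[
 O=\{(s,x):0\le s<t+1,\ s<T(x)-(N+2)\Theta\}.
\]
Let $u$ solve \eqref{eq.occ} with $s_1=t+1$ and with $\phi$ supported in $O$. Extend $u$ by zero to later times. Let $\phi$ increase to infinity on $O$. Since $\mu$ is continuous, the probability that $\mu(s)$ charges the section of $O$ at some time $s$ is at most $\sup_\phi\langle\mu(0),u(0)\rangle$. We bound $u(0,z)$ for $z\in\supp\mu(0)$.

Let $\tau_i$ be the hitting time of $\overline{Q_i}$ by $X$, with $\tau_0=0$, and let $\tau_{>i}=\min_{k>i}\tau_k$. Give index $i$ the deadline $t_i=T(x_i)-i\Theta$. Let $\tau$ be the first time $s$ at which one of the following occurs:
\begin{enumerate}
\item[(1)] $s=\tau_i\le t_i$ and $\tau_i<\tau_{>i}$, for some $i\ge1$;
\item[(2)] $s\le T(X_s)-(N+1)\Theta$;
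\item[(3)] $s=t+1$.
\end{enumerate}
By (2), the path stays in $B(0,2R)$ up to time $\tau$, and $\phi$ vanishes along it. Also $\phi=0$ on $[\tau,\infty)\times B(X_\tau,2)$. Apply Lemmas \ref{lem.KO} and \ref{lem.local}(d) to the time reversal of $u$ on $[\tau,\tau+2]$. This gives $u(\tau,X_\tau)\le\ell$, whatever the size of $\phi$. Since $\se_su(s,X_s)$ is a submartingale up to $\tau$,
\begin{equation}\label{eq.ubound}
 u(0,z)\le\ell\,E_z[\se_\tau;\ \tau<t+1].
\end{equation}

\textit{Step 2: induction over the islands.} Put $\lambda'_j=\lambda_j+\ell^{-1/2}$, $w_0=1$ and, for $j\ge1$,
\[
 w_j=E_z\big[\se_{\tau_j}e^{-\lambda'_j(\tau_j-t_j)};\ t_j<\tau_j<\min(\tau,\tau_{>j})\big].
\]
For a stopping time $\varsigma\le\tau$, let $j(\varsigma)$ be the largest $j$ with $\tau_j<\varsigma$, or $0$ if there is none. On $\{j(\varsigma)=j\}$ the path stays in $V_j$ during $[\tau_j,\varsigma)$. If $j\ge1$, rule (1) also forces $\tau_j>t_j$. Moreover
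\[
 \lambda'_j\sigma_j|X_\varsigma-x_j|\le\gamma(\lambda'_j)|X_\varsigma-X_{\tau_j}|+CR\ell^{-1/2}.
\]
The strong Markov property at $\tau_j$ and Theorem \ref{thm.cross}(i), with $D=V_j$ and $\lambda=\lambda'_j$, now give
\begin{equation}\label{eq.key}
 E_z\big[\se_\varsigma\,e^{-\lambda'_j(\varsigma-t_j)+\lambda'_j\sigma_j|X_\varsigma-x_j|};\ j(\varsigma)=j\big]\le w_je^{\Theta}.
\end{equation}

On the event defining $w_i$ we have $j=j(\tau_i)<i$. By \eqref{eq.triangle},
\begin{equation}\label{eq.deadline}
 t_i-t_j\le\sigma_j|X_{\tau_i}-x_j|-\Theta/2 .
\end{equation}
Since $\tau_i>t_i$ and $\lambda'_i\ge\lambda'_j\ge4$, it follows that
\[
 -\lambda'_i(\tau_i-t_i)\le-\lambda'_j(\tau_i-t_i)\le-\lambda'_j(\tau_i-t_j)+\lambda'_j\sigma_j|X_{\tau_i}-x_j|-2\Theta .
\]
So \eqref{eq.key} with $\varsigma=\tau_i\wedge\tau$ gives $w_i\le e^{-\Theta}\sum_{j<i}w_j$. By induction, $w_i\le1$ for all $i$.

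Finally let $\tau<t+1$ and $j=j(\tau)$. Then $\tau-t_j\le\sigma_j|X_\tau-x_j|-\Theta/2$. In case (1) this follows from \eqref{eq.deadline}, which again holds because $j<i$. In case (2) it follows from \eqref{eq.triangle}. The exponential in \eqref{eq.key} is thus at least $e^{2\Theta}$ at $\varsigma=\tau$, and
\[
 E_z[\se_\tau;\ \tau<t+1]\le(N+1)e^{-\Theta}.
\]
Together with \eqref{eq.ubound}, this proves the first claim.

\textit{Step 3: one leg of a chain.} Let $u$ be a non-negative solution of \eqref{eq.KPP}, let $y\in B(0,4R)$ and let $i\ge1$. We claim that
\begin{equation}\label{eq.link}
 u(s)\ge\vartheta^2f_y\quad\Longrightarrow\quad u(s')\ge\vartheta^2f_{x_i}\ \text{ for all }s'\ge s+\sigma_i|y-x_i|+R\ell^{-1/5}.
\end{equation}
Let $\psi_i$ be the ground state of $Q_i$, with supremum one. Apply Theorem \ref{thm.cross}(ii) with $\lambda=\lambda_i$ and $x=x_i$, and then \eqref{eq.logistic}. We get $u\ge c_*\psi_i\ge\vartheta\psi_i$ at all times after $s+\sigma_i|y-x_i|+R\ell^{-1/5}/\lambda_i$. Lemma \ref{lem.local}(a) gives $\int\psi_i\ge\ell^{-o(1)}$. By \eqref{eq.linear} and Lemma \ref{lem.local}(b), a further time $2\ell$ later we have $u\ge\vartheta^2f_{x_i}$. This proves \eqref{eq.link}.

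\textit{Step 4: the second claim.} Let $n_0=n_0(\xi)$ be the first integer with $\Lambda(B(0,n_0))\ge1$, and let $\psi$ be the ground state of this ball, with supremum one. W.h.p.\ $n_0\le\ell$. Let $y\in\frac12\ZZ^2$ satisfy $T(y)\le t-\delta_t/2$, so that $|y|\le2R$. Choose a smooth $\varphi_y$ with $f_y\le\varphi_y\le\1_{B(y,1/2)}$, and let $u=U_\cdot\varphi_y$.

Follow an optimal chain backwards from $y$, using \eqref{eq.link} on each leg. On the last leg, replace the origin by an island center $x_\star$ with $|x_\star|\le R(\log t)^{-20}$. Its slowness is at most $\sigma_0$. Hence $u\ge\vartheta^2f_{x_\star}$ at time $T(y)+|x_\star|+(N+1)R\ell^{-1/5}$.

Now move to the origin in unit steps by \eqref{eq.slow}, and cover $B(0,n_0)$ by one more application of it. This takes time at most $C(|x_\star|+\ell)$ and leaves an amplitude of at least $\vartheta^2\exp(-C(|x_\star|+\ell)(\log t)^{12})$. By \eqref{eq.logistic},
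\[
 U_s\varphi_y\ge c_*\psi\qquad\text{for all }s\ge T(y)+R(\log t)^{-7}.
\]
In particular this holds for $s=t-\sqrt t$. By \eqref{eq.laplace},
\[
 \PP^\xi\big(\langle\mu(t),\varphi_y\rangle=0\mid\mathcal F_{\sqrt t}\big)\le\exp\big(-c_*\langle\mu(\sqrt t),\psi\rangle\big).
\]
By Lemma \ref{lem.persist}, $\langle\mu(\sqrt t),\psi\rangle\ge\sqrt t$ w.h.p.\ on $\fS$. A union bound over the $O(R^2)$ points $y$ finishes the proof, since every unit ball contains a ball $B(y,1/2)$ with $y\in\frac12\ZZ^2$.
\end{proof}

\section{Proof of the main theorem}\label{sec.proof}

Put $h_\circ=-2\log L$, $\sigma_\circ=\sigma(h_\circ)$ and $\sigma_\bullet=\sigma(-L)$, and define
\[
 m_t=t/\sigma_\circ,\qquad\tilde m_t=t/\sigma_\bullet .
\]
By \eqref{eq.sigma}, both are asymptotic to $R$, and $m_t-\tilde m_t\sim Lb_t$, where $L\sim\frac12\log\log t$. Let
\[
 J=[\tilde m_t-3Lb_t,\ \tilde m_t+3Lb_t].
\]
We study $T$ under $\bP$ at distances $r\in J$, all of which satisfy $r\sim R$. Note that, by \eqref{eq.sigma}, raising a height by one saves a time of about $\sigma_\bullet b_t$ over the distance $R$.

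\begin{lem}\label{lem.tip}
Let $\fG_t=\max_{i\ge1}(h_i-h_\circ-L|x_i|/R)$. Then $\bP(\fG_t\le u)\to\exp(-2\pi e^{-u})$. In probability, uniformly in $r\in J$,
\[
 \min_{|x|=r}T(x)=\sigma_\circ\big(r-b_t(\fG_t+o(1))\big).
\]
\end{lem}
\begin{proof}
The points $(Lx_i/R,\,h_i-h_\circ)$ converge to a Poisson process with intensity $dx\,e^{-h}dh$. For each $K$, first moments show that those with $h-|x|/2\ge-K$ are tight in number and location. Since $\int_{\RR^2}e^{-|x|}dx=2\pi$, the limit law of $\fG_t$ follows.

\textit{Upper bound.} Let $i$ attain $\fG_t$. With probability close to one for large $K$, we have $|h_i-h_\circ|\le K$ and $R/(KL)\le|x_i|\le KR/L$. Consider the rectangle of points whose coordinate along the ray to $x_i$ lies in $[R/L^2,2R/L^2]$ and whose distance from this ray is at most $\eps R/L^2$.

For a given ray, this rectangle contains on average at least $L$ islands of height at least $-L-5\log L$. The expected number of candidates for $i$ is bounded, so by independence the rectangle contains such an island $x'$ w.h.p. Take the chain $0\to x'\to x_i$ and continue radially to the circle of radius $r$. The detour through $x'$ adds length $O(b_t/L^2)$. The low height $h_0$ on the first leg adds time $O(\sigma_\circ b_t/L)$. By \eqref{eq.sigma}, the total time is at most
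\[
 \sigma_\circ\big(r-b_t(h_i-h_\circ-L|x_i|/R+o(1))\big).
\]

\textit{Lower bound.} Take an optimal chain to the circle, with increasing heights and last index $i$. Its time is at least $\sigma_i$ times its length. By the upper bound and $h_i\le\log L$, w.h.p.\ we have $h_i\ge-3\log L$, and the length is at most $r+Cb_t\log L$. So each earlier island $j$ of the chain lies in the ellipse
\[
 |x_j|+|x_i-x_j|\le|x_i|+Cb_t\log L,
\]
which has area at most $C\eps R^2\sqrt{\log L}$. Put $h'=-L+4\log L$. The expected number of such pairs with $h_i\ge-3\log L$ and $h_j\ge h'$ is at most
\[
 CL^3\cdot\eps\sqrt{\log L}\,e^{-h'}=C\sqrt{\log L}/L\longrightarrow0 .
\]
Hence w.h.p.\ all earlier heights are below $h'$, and the time of the chain is at least
\[
 \sigma(h')|x_i|+\sigma_i(r-|x_i|)=\sigma_\circ\Big(r-b_t\big[(1+o(1))(h_i-h_\circ)-(1+o(1))L|x_i|/R\big]\Big).
\]
By the tightness noted at the start, the bracket is at most $\fG_t+o(1)$.
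\end{proof}

\begin{lem}\label{lem.dir}
Define $A_t(z,r)$ by $T(re^{i\eps z})=\sigma_\bullet(r-b_tA_t(z,r))$. Then $\fA(z)$ is almost surely finite. Jointly for finitely many $z$, both $\inf_{r\in J}A_t(z,r)$ and $\sup_{r\in J}A_t(z,r)$ converge in law to the same variable $\fA(z)$.
\end{lem}
\begin{proof}
Give an island with center $(Rs,\eps Rz')$ and height $h-L$ the coordinates $(s,z',h)$. Since $\eps=e^{-L}$, these points converge locally to a Poisson process with intensity $ds\,dz'\,e^{-h}dh$. In this proof, heights refer to the new coordinate $h$. Let $T_M\le T$ be the passage time obtained by raising the height of the origin to $-M$, and let $A^M_t\ge A_t$ be the corresponding quantity.

\textit{Step 1: fixed $M$.} An optimal chain for $T_M$ may be taken with increasing heights, all at least $-M$. Let $h$ be its last height. Comparison with the straight segment shows that its length is at most $r+Cb_t(h+M)$. So all its islands satisfy
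\[
 |s|\le2,\qquad|z'|\le C\big(1+|z|+\sqrt{h+M}\big).
\]
The expected number of islands that have $h\ge K$ and satisfy these bounds with their own height is at most $C_z\sqrt{K+M}\,e^{-K}$. Therefore, outside an event whose probability tends to zero as $K\to\infty$ with $K\ge M$, the chain only uses points of the box $[-2,2]\times[-K,K]\times[-M,K]$. The same comparison localizes $\fL_M(z)$.

By Skorokhod's theorem we may assume that the finitely many points in the box converge almost surely. Their limits have distinct $s$-coordinates, different from $0$ and $1$. A chain along which $s$ is not increasing has excess length of order $R$, so it is not optimal. On the other chains, a leg with increments $(\Delta s,\Delta z)$ and initial height $h$ takes time
\[
 \sigma_\bullet\Big(R\Delta s+b_t\Big[\frac{(\Delta z)^2}{\Delta s}-h\Delta s+o(1)\Big]\Big).
\]
The terms $R\Delta s$ sum to $r\cos(\eps z)=r-b_t(z^2+o(1))$. Thus $A^M_t(z,r)$ converges to $\fL_M(z)+z^2$, uniformly in $r\in J$ and jointly for finitely many $z$ and $M$.

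\textit{Step 2: removing $M$.} We show that
\begin{equation}\label{eq.cauchy}
 \lim_{M\to\infty}\limsup_{t\to\infty}\bP\Big(\sup_{r\in J}(A^M_t-A_t)(z,r)>CMe^{-M/3}\Big)=0 .
\end{equation}
Let $p\in\RR^2$ be the end of the first leg of an optimal chain for $T_M$. By Step 1 with $K=M$, we may assume that $p$ is the target or one of the islands in the box. The expected number of these islands is at most $CMe^M$.

Let $s_M$ be a dyadic number in $[e^{-M/3},2e^{-M/3}]$. For each dyadic $s$ with $L^{-2}\le s\le\min(s_M,|p|/4R)$, consider the rectangle of points whose coordinate along the ray to $p$ lies in $[sR,\frac32sR]$ and whose distance from this ray is at most $\eps sR$. For a given ray, it contains no island of height at least $3\log s$ with probability at most $e^{-c/s}$. By independence and a union bound over $p$ and $s$, all these rectangles contain such an island, except with probability $CMe^M\exp(-ce^{M/3})$. The direction of the target does not depend on $r$, so this holds for all $r\in J$ at once.

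Replace the first leg by the chain that visits these islands in order of increasing $s$ and ends at $p$. This adds length at most $Cb_t\sum_{s\le s_M}s$. The leg leaving the origin now has length $O(R/L^2)$ and height $-O(L)$. The leg leaving the rectangle at scale $s$ has height at least $3\log s$ and length $O(sR)$. The only possible exception is the leg leaving scale $s_M$, which may be long but has height at least $-M$. So
\[
 T-T_M\le C\sigma_\bullet b_t\Big(\frac1L+\sum_{s\le s_M}s\log\frac1s\Big),
\]
which proves \eqref{eq.cauchy}.

For $M'>M$ we have $A_t\le A_t^{M'}\le A_t^M$. Hence \eqref{eq.cauchy} and Step 1 show that $\fL_M(z)$ is Cauchy in probability, so $\fA(z)$ is finite. They also give the claimed convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By \eqref{eq.triangle} and Lemma \ref{lem.islands}, w.h.p.\ every $x$ with $T(x)\le t+2\delta_t$ satisfies $|x|\le\tilde m_t+2Lb_t$. Also $\delta_t=o(\sigma_\bullet b_t)$. So Theorem \ref{thm.approx} and Lemmas \ref{lem.tip} and \ref{lem.dir} give, in probability under $\PP(\,\cdot\mid\fS)$,
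\[
 \frac{\fR_t-m_t}{b_t}=\fG_t+o(1),\qquad\frac{\fR_t(\eps z)-\tilde m_t}{b_t}=A_t(z,\tilde m_t)+o(1).
\]
The same holds for the range up to time $t$.

It remains to check that conditioning does not change the limit laws. Under $\PP(\,\cdot\mid\fS)$ the noise has the bounded density $\PP^\xi(\fS)/\PP(\fS)$ with respect to $\bP$. This density can be approximated in $L^1$ by functions of the noise in a fixed ball. W.h.p.\ no island meets $B(0,2\ell)$, so w.h.p.\ the islands coincide with a function of the noise outside $B(0,\ell)$. They are thus asymptotically independent of the density. This proves (i) and the convergence in (ii).

The shear $(s,z,h)\mapsto(s,z+cs,h)$ preserves the law of $\Pi$. It adds $2cz+c^2$ to the quadratic cost of every chain ending at $z$. Hence $\fA$ is stationary.

A chain whose highest point is $(s,z',h)$ has value at most $\max(h-z'^2,0)$. So $P(\fA(0)>u)\le\sqrt\pi\,e^{-u}$ for $u>0$. For the lower bound, fix a small $\delta>0$. The scaling $(s,z,h)\mapsto(cs,cz,h+2\log c)$ also preserves the intensity. Together with the shear, it gives a constant $K_\delta$ such that the passage value from the origin to any given point of $[\delta,2\delta]\times[0,\delta]$ exceeds $-K_\delta$ with probability at least $1/2$. This value depends only on points with smaller $s$.

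Count the points of $\Pi$ in this rectangle with height at least $u'$ and passage value above $-K_\delta$. Their number has mean at least $c_\delta e^{-u'}$ and second factorial moment at most $e^{-2u'}$. So for large $u'$ there is such a point with probability at least $c_\delta e^{-u'}/2$, and then $\fA(0)\ge(1-2\delta)u'-K_\delta-1$. Letting $\delta\to0$ gives $\log P(\fA(0)>u)\sim-u$.
\end{proof}

\appendix
\section{Proofs of some technical lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{lem.conj}]
On a unit ball, the norm of $W$ has Gaussian tails. That of $Z$ has exponential tails, since $Z$ lies in the Wiener chaoses of order at most two. A union bound gives the probability of $\Omega_t$.

Multiply $W$ and $Z$ by a smooth cutoff that equals one on $B(0,6R)$ and vanishes outside $B(0,6R+1)$, and keep the same notation. Multiplication is continuous from $C^{-1/4}\times C^{1/2}$ to $C^{-1/4}$. For $\eta\ge1$, the operator $(\eta-\Delta)^{-1}$ maps $C^{-1/4}$ to $C^{3/2}$ with norm at most $C\eta^{-1/8}$. Take $\eta=C''(\log t)^8$ with $C''$ large. By contraction, the equation
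\[
 (\eta-\Delta)V=2\nabla W\cdot\nabla V+Z
\]
has a solution with $\|V\|_{C^{3/2}}\le1$, which depends continuously on $(W,Z)$. Put $Y=W+V$ and $q=\eta V+|\nabla V|^2$.

For mollified noise, $\Delta Y+|\nabla Y|^2+\xi_\alpha-C_\alpha=q$ in $B(0,6R)$, and integration by parts gives the formula for $\fE$. The pair $(Y,q)$ converges uniformly in probability as $\alpha\to0$, so the formula holds in the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.KO}]
Let $0\le\zeta\le1$ be compactly supported in $B(x,n)$, equal to one on $B(x,n/2)$, with $|\nabla\zeta|\le3/n$. Put $y(s)=\int u(s)^2\zeta^6$. Test the inequality with $u\zeta^6$ and use \eqref{eq.product} with $\eta=\zeta^3$. By Young's inequality,
\[
 \tfrac12y'\le\Lambda y+9\int u^2\zeta^4|\nabla\zeta|^2-\frac\kappa2\int u^3\zeta^6\le\Lambda y-\frac\kappa4\int u^3\zeta^6+C\int|\nabla\zeta|^6 .
\]
H\"older's inequality gives $\int u^3\zeta^6\ge cy^{3/2}/n$. Hence $y'\le2\Lambda y-cy^{3/2}/n+Cn^{-4}$. For large $C_\kappa$, the function $C_\kappa^2n^2(\Lambda+n^{-2}+s^{-1})^2$ is a supersolution of this differential inequality, and it is infinite at $s=0$.
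\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.persist}]
Let $n$ be so large that $B(0,n/4)$ contains $\supp\mu(0)$ and $\Lambda(B(0,n))\ge1$. Let $\psi$ be the ground state of $B(0,n)$, with supremum one. Then $c_*\psi$ is a stationary subsolution of \eqref{eq.KPP}, and a large multiple of $e^Y$ is a supersolution. So the Dirichlet solution in $B(0,n)$ started from $c_*\psi$ increases to a bounded positive solution $w$ of $\fH w=\frac\kappa2w^2$.

For $s\ge1$, the function $s^{-1}U_\cdot\varphi$ is a subsolution. Also $U_1\varphi$ is continuous and positive. Hence $U_1(\varphi/s)\ge cs^{-1}\psi$. By \eqref{eq.logistic}, $U_{s'}(\varphi/s)\ge c_*\psi$ at a time $s'=O(\log s)$. Therefore $\liminf_sU_s(\varphi/s)\ge w$, and
\begin{equation}\label{eq.surv}
 \limsup_{s\to\infty}\EE^\xi\big[e^{-\langle\mu(s),\varphi\rangle/s}\big]\le e^{-\langle\mu(0),w\rangle}<1 .
\end{equation}
By \eqref{eq.laplace}, the zero measure is absorbing. So the integrand is eventually one on $\fS^c$, and $\PP^\xi(\fS)>0$.

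Next, \eqref{eq.gs} gives $\fH-\frac\kappa2w\le0$ on $B(0,n)$. For any non-negative $\tilde\varphi\in C_c^\infty$, the function $v=(U_\cdot\tilde\varphi-w)_+$ satisfies $\partial_sv\le(\fH-\frac\kappa2w)v-\frac\kappa2v^2$ in this ball. Lemma \ref{lem.KO} gives $\|v(s)\|_{L^2(B(0,n/2))}\le C/n$ for $s\ge n^2$. By the local bound for subsolutions, $v(s)\le C_\xi/n$ on $\supp\mu(0)$ for $s\ge n^2+1$. Here $C_\xi$ depends neither on $n$ nor on $\tilde\varphi$.

Letting $\tilde\varphi$ increase to infinity in \eqref{eq.laplace}, we find
\[
 \PP^\xi(\fS^c)\ge\exp\big(-\langle\mu(0),w\rangle-C_\xi\langle\mu(0),1\rangle/n\big).
\]
Insert this into \eqref{eq.surv} and let $n\to\infty$. The upper limit in \eqref{eq.surv} is then at most $\PP^\xi(\fS^c)$. Hence $\EE^\xi[e^{-\langle\mu(s),\varphi\rangle/s};\,\fS]\to0$, which is the claim.
\end{proof}

\end{document}
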